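\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\T}{\top}
\newcommand{\wt}{\widetilde}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\Area}{\textup{\textsc{Area}}}
\newcommand{\Dec}{\textup{\textsc{Decode}}}

\title{Dynamic Streaming Spectral Sparsification of Directed Graphs\\ in Nearly Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
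We study spectral sparsification of \emph{directed} graphs in single pass dynamic streams. We give a linear sketch of $\wt O(\e^{-2}n)$ bits, with $\wt O(1)$ update time, from which an $\e$-spectral sparsifier of an $n$-vertex directed graph can be recovered in polynomial time. The sparsifier is a reweighted subgraph that preserves degree imbalances exactly. This yields Eulerian sparsifiers, singular value sparsifiers and approximate solutions of Eulerian Laplacian systems in one pass. The space bound for sparsification is optimal up to polylogarithmic factors. Such a bound was previously known only for undirected graphs [Kapralov et al.'14, '19].

Known constructions of directed sparsifiers decompose the graph and then preserve degrees inside each piece, but a sketch is fixed before any decomposition is available. Our main technical contribution is a nonlinear decoder that recovers the antisymmetric part of the sampling error from vertex imbalances alone. It writes this error as an integral of winding angles. Since the graph is an integer vector, the imbalances determine each angle modulo $2\pi$, and we show that most of the angles are small enough for this to determine them.
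\end{abstract}

\section{Introduction}

A linear sketch of a graph is a short list of linear measurements of its edge vector, chosen without looking at the graph. It can be maintained while edges are inserted and deleted, and it is the standard tool for computing in \emph{dynamic graph streams}. Ahn, Guha and McGregor showed that sketches of nearly linear size determine connectivity~\cite{AGM12a} and approximate all cuts~\cite{AGM12b}. Kapralov, Lee, Musco, Musco and Sidford~\cite{KLMMS} extended this to spectral sparsifiers, and Kapralov, Nouri, Sidford and Tardos~\cite{KNST} reduced the recovery time to nearly linear. Up to logarithmic factors, this settles spectral sparsification of undirected unweighted graphs in the model.

Over the same period spectral graph algorithms were extended to directed graphs. Cohen et al.~\cite{CKP17} defined spectral sparsifiers of \emph{Eulerian} graphs, in which every vertex has equal in-degree and out-degree. These sparsifiers are the central primitive in fast algorithms for directed Laplacian systems and for non-reversible Markov chains~\cite{CKP16,CKP17,CKK18}. Offline, the basic results on size and construction time now match the undirected ones~\cite{PSZZ}. To our knowledge, however, no single pass dynamic streaming algorithm with subquadratic space has been given for them.

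There is a specific obstacle. An undirected sparsifier can be obtained by sampling edges independently~\cite{SS11}, and the sketches of~\cite{KLMMS,KNST} recover such a sample. A directed sparsifier must preserve the difference between out-degree and in-degree at each vertex exactly, which independent sampling does not do. Repairing the degrees globally is not enough either (see Example~\ref{ex:cycle}). Known constructions therefore decompose the graph into expanders~\cite{CKP17,APPSV}, short cycles~\cite{CGPSSW}, or clusters of small effective resistance diameter~\cite{JSSTZ,PSZZ}, and preserve the imbalances \emph{within every piece}. In a dynamic stream the pieces become known only at the end, when it is too late to measure their degrees. We show that these measurements are unnecessary.

\paragraph{Our result.} For a directed graph $G$ with adjacency matrix $A$, let $\vec L_G=D_{\rm out}-A^\T$ be its directed Laplacian, and let $L_G$ be the Laplacian obtained by ignoring directions. A reweighted subgraph $H$ is a \emph{directed $\e$-sparsifier} of $G$ if out-degree minus in-degree is the same in $H$ and $G$ at every vertex, and
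\begin{equation}\label{eq:def}
|x^\T(\vec L_H-\vec L_G)y|\le \e\sqrt{x^\T L_Gx\cdot y^\T L_Gy}\qquad\text{for all }x,y\in\R^n.
\end{equation}
For Eulerian $G$ this is the usual notion of an Eulerian sparsifier~\cite{CKP17,JSSTZ}. For general $G$ it is the degree balance preserving approximation of~\cite{Zhao}.

\begin{theorem}[Streaming Sparsification of Directed Graphs]\label{thm:main}
For every $\e\in(0,1)$ there is a single pass algorithm that maintains a linear sketch of an unweighted directed graph $G$ under arc insertions and deletions, using $\e^{-2}n\log^{O(1)}n$ bits and $\log^{O(1)}n$ time per update. From the sketch it recovers, with high probability, a directed $\e$-sparsifier of $G$ with $\e^{-2}n\log^{O(1)}n$ arcs. Recovery takes $n^{O(1)}$ time and stays within the same space bound.
\end{theorem}

The space is optimal up to logarithmic factors: for $\e>n^{-1/2}$, even approximating all cuts of an undirected graph takes $\Omega(\e^{-2}n)$ bits~\cite{ACKQWZ}. The recovery time is polynomial, as in~\cite{KLMMS}. We leave open whether it can be made nearly linear, as in~\cite{KNST}.

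Each measurement involves only the arcs at one vertex. So the theorem also gives a one-round protocol with shared randomness in which every vertex sends $\e^{-2}\log^{O(1)}n$ bits. It has the following further consequences.

\begin{corollary}\label{cor:apps}
Within the bounds of Theorem~\ref{thm:main}, and with high probability, one can do the following.
\begin{enumerate}
\item Compute a singular value sparsifier~\cite{APPSV} of any unweighted directed graph. This is a reweighted subgraph $H$ with the same in-degrees and out-degrees such that, for all $x,y$,
\[
|x^\T(A_H-A)y|\le\e\sqrt{x^\T(D_{\rm out}-AD_{\rm in}^+A^\T)x\cdot y^\T(D_{\rm in}-A^\T D_{\rm out}^+A)y}.
\]
\item For connected Eulerian $G$ and every $b\perp\mathbf 1$ given after the stream, find $x'$ with $\|x'-\vec L_G^+b\|_{L_G}\le\e\|\vec L_G^+b\|_{L_G}$. One can also approximate all commute times of the random walk on $G$ within a factor $1\pm\e$.
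\item Handle integer weights up to $n^{O(1)}$, provided that each update inserts or deletes an arc together with its whole weight.
\end{enumerate}
\end{corollary}

\paragraph{Winding angles, resistance sampling, and electrical routing.} The proof separates the choice of arcs from the choice of weights. We show that an ordinary effective resistance sample \emph{supports} a directed sparsifier (Lemma~\ref{lm:support}). This part builds on Jambulapati et al.~\cite{JSSTZ}, who showed that electrical routing repairs degrees at small spectral cost inside a cluster of small resistance diameter. As in Peng et al.~\cite{PSZZ}, the repair is routed on a separately chosen set of arcs. The resulting weights depend on the unknown graph. Our main lemma (Lemma~\ref{lm:main}) estimates $\vec L_G$ from the sketch, and good weights can then be found by convex programming.

Several of our tools are classical. Recovering a small real number from its residue is the principle of phase unwrapping and of phase estimation~\cite{Kitaev}. Our test vectors are spectral graph wavelets~\cite{HVG} built from the matrices $L+\gamma I$ of~\cite{LMP,KLMMS}, cut along PageRank level sets~\cite{ACL}. The proof of Lemma~\ref{lm:support} uses the Doob (ground state) transform and Caccioppoli's inequality. We prove the versions that we need.

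\paragraph{Prior work.} Besides the results above, undirected graph sketches are known for spanners~\cite{FKN}, minimum cut~\cite{LNSW} and weighted cut sparsifiers~\cite{CKL,LMW}. If weights may be changed by arbitrary increments, there are superlinear lower bounds on the sketching dimension even for undirected spectral sparsifiers~\cite{CKL,CCY}. This is why we use the update model of~\cite{KLMMS,KNST}. For directed graphs, insertion-only streams can be handled by applying merge-and-reduce to an offline construction. Zhao~\cite{Zhao} maintains directed sparsifiers under insertions and deletions with polylogarithmic update time, in a model where the whole graph may be stored.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{General Notation.} Let $G=(V,E)$ have $n$ vertices. An arc is an ordered pair $e=(u,v)$ of distinct vertices, and both $(u,v)$ and $(v,u)$ may be present. Let $\chi_v$ be the indicator vector of $v$ and let $\bb_e=\bb_{uv}=\chi_u-\chi_v$. For $x\in\R^V$ put $\nabla_ex=x_u-x_v$ and $\bar x_e=(x_u+x_v)/2$. For a real vector $f$ indexed by arcs define
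\[
\partial f=\sum_ef_e\bb_e,\qquad L(f)=\sum_ef_e\bb_e\bb_e^\T,\qquad C(f)=\sum_{e=(u,v)}f_e(\chi_u\chi_v^\T-\chi_v\chi_u^\T).
\]
We call $\partial f$ the \emph{imbalance} of $f$. For $f\ge0$, the \emph{energy} of $x$ is $\En_f(x)=x^\T L(f)x$. We identify a set of arcs with its indicator vector, so that $L_G=L(E)$. The directed Laplacian of $f$ is
\begin{equation}\label{eq:split}
\vec L(f)=\sum_{e=(u,v)}f_e\bb_e\chi_u^\T=\tfrac12\big(L(f)+C(f)+\mathrm{diag}(\partial f)\big).
\end{equation}
Since $2\bar y_e\nabla_ex=(x_uy_u-x_vy_v)+(x_uy_v-x_vy_u)$, we have
\begin{equation}\label{eq:circ}
x^\T C(f)y=2\sum_ef_e\,\bar y_e\nabla_ex\qquad\text{whenever }\partial f=0.
\end{equation}

Logarithms are in base $2$. We set $\ell=\lceil\log n\rceil+1$ and let $q=\Theta(\log n)$ be a sufficiently large even integer. ``With high probability'' means with probability $1-n^{-c}$ for an arbitrarily large constant $c$, so we freely take union bounds over polynomially many events. We assume $\e>n^{-1/2}$, since otherwise we can store the adjacency matrix.

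\medskip\noindent\textbf{Effective Resistance.} For weights $w\ge0$ and vertices $u,v$ in one connected component, let $R^w_{uv}=\bb_{uv}^\T L(w)^+\bb_{uv}$. This is the least number $R$ such that $(x_u-x_v)^2\le R\,\En_w(x)$ for all $x$. We use the following standard consequences of the maximum principle.

\begin{fact}\label{fact:max}
Let $w\ge0$, $\gamma\ge0$ and $M=L(w)+\gamma I$. Call $x$ harmonic at $a$ if $(Mx)_a=0$.
\begin{enumerate}
\item Suppose that $\gamma>0$ or that $w$ is connected. Every function $x$ on a nonempty set $S$ has a unique extension that is harmonic outside $S$. It has the form $\sum_{c\in S}x_ch_c$, where the functions $h_c\ge0$ do not depend on $x$ and satisfy $\sum_ch_c\le1$.
\item If $\gamma>0$, then $\Gamma=M^{-1}$ has row sums $1/\gamma$, and $0\le\Gamma(c,a)\le\Gamma(c,c)$ for all $a,c$.
\item If $u,v$ lie in one component, then all entries of $M^+\bb_{uv}$, and all differences of two entries, are at most $R^w_{uv}$ in absolute value.
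\end{enumerate}
\end{fact}

\noindent\textbf{Spectral Approximation.} We run the algorithm of~\cite{KNST} (Theorem~\ref{thm:knst}) with accuracy $1/3$ on the arcs with $u<v$, and separately on those with $u>v$. Adding the outputs and scaling by $3/2$ gives \emph{reference weights} $\wt w$, with $n\log^{O(1)}n$ nonzero entries, such that
\begin{equation}\label{eq:ref}
L_G\preceq L\preceq2L_G,\qquad\text{where }L:=L(\wt w).
\end{equation}
All other sketches use independent randomness, so we treat $\wt w$ as fixed. The nonzero eigenvalues of $L$ lie in $[n^{-2},4n]$. We write $R_e=\bb_e^\T L^+\bb_e$. For a matrix $M$ we write $\|M\|_L=\|L^{+/2}ML^{+/2}\|$, where $\|\cdot\|$ is the operator norm. For a vector $x$ we write $\|x\|_{L_G}^2=x^\T L_Gx$.

\section{Main result}

Section~\ref{sec:overview} explains the idea informally. Section~\ref{sec:alg} states the algorithm and proves that it is correct. Section~\ref{sec:sketches} describes how the sketches are maintained, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

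\subsection{Overview of the approach}\label{sec:overview}

In~\eqref{eq:split}, the imbalance can be stored exactly and the symmetric part is an undirected Laplacian. The difficulty lies in $C(E)$.

\begin{example}[Thick Cycle]\label{ex:cycle}
Place $t=n^{3/4}$ layers of $s=n^{1/4}$ vertices around a cycle. Join consecutive layers by a dense random set of arcs in both directions. On layer $j$ let $x=\cos(2\pi j/t)$ and $y=\sin(2\pi j/t)$. Both vectors have energy $\Theta(s^2/t)$. A circulation $f$ that sends one unit around the cycle has $x^\T C(f)y\approx2\pi$. So a sparsifier must reproduce the net flow around the cycle up to $O(s^2/t)=O(n^{-1/4})$.

Resistance sampling keeps an arc with probability about $1/s$. Ignoring logarithms, it makes an error of about $s^{3/2}$ in the net flow between two layers. Repairing the imbalances by an electrical flow averages these errors over the layers. This leaves an error of about $s^{3/2}/\sqrt t=1$, which is polynomially too large.
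\end{example}

Offline algorithms cut this cycle into segments and repair each segment separately. The arcs between two segments have no larger resistance than the others, so a heavy hitters sketch does not single them out. We are led to the following question.

\begin{center}
\fbox{\parbox{0.88\textwidth}{\centering Can the antisymmetric part of the sampling error be recovered from its vertex imbalances?}}
\end{center}

For real-valued errors the answer is no, since a circulation has no imbalance. But the error made by discarding a random half of the arcs and doubling the rest is a vector $\xi$ of \emph{signs}.

\paragraph{Reading small angles from imbalances.} In Example~\ref{ex:cycle}, give the vertices of layer $j$ the angle $\varphi=2\pi j/t$. Let $\Theta(e)=\pm2\pi/t$ be the angle through which the arc $e$ turns. We want to know $\Phi=\sum_e\xi_e\Theta(e)$. Since $\xi$ is integral,
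\[
\Phi\equiv-\langle\partial\xi,\varphi\rangle\pmod{2\pi}.
\]
The variance of $\Phi$ is $O(s^2/t)\ll1$. Hence the known quantity $\sin\Phi$ differs from $\Phi$ by at most $\Phi^2\approx s^2/t$. The error is now proportional to the \emph{energy} and not to its square root, which is the scaling that~\eqref{eq:def} requires.

\paragraph{General graphs.} A pair $x,y$ draws the graph in the plane, and $x^\T C(\xi)y$ is twice the signed area swept out by $\xi$. Area is the integral, over points $p$, of the winding angle around $p$. We estimate each angle by its sine. The total error is at most the integral of the squared angles, and this exceeds the energy of the drawing only by logarithmic factors.

This handles one pair $x,y$. To handle all pairs, we expand $x$ and $y$ in a fixed family of nonnegative test vectors with small overlap. We arrange that the error for two test vectors depends only on the energy that each has \emph{on the support of the other}. The errors then sum to a polylogarithmic bound in operator norm. Finally, we split the arcs into $K$ random buckets and decode each bucket separately. The decoder is an odd function, so the errors of different buckets have independent signs, and we gain a factor of about $\sqrt K$.

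\subsection{Our algorithm and its correctness}\label{sec:alg}

Let $\eta=\e/12$. Let $K=\Theta(\e^{-2}\log^{15}n)$ be a power of two, with a sufficiently large constant.

\paragraph{The sketch.} For each level $0\le i<\ell$ we draw three independent objects: a $q$-wise independent uniform hash function $k_i$ from arcs to $[K]$, a $q$-wise independent uniform hash function $s_i$ from arcs to $\{\pm1\}$, and a uniform vector $\sigma_i\in\{\pm1\}^K$. Put
\[
\xi_i(e)=\sigma_i(k_i(e))\,s_i(e),\qquad E_0=E,\qquad E_{i+1}=\{e\in E_i:\xi_i(e)=1\}.
\]
We maintain $\partial E$ and, for all $i$ and $k$, the vector
\begin{equation}\label{eq:sketch}
\mm_{i,k}=\sum_{e\in E_i:\ k_i(e)=k}\xi_i(e)\,\bb_e .
\end{equation}

\paragraph{The sample.} For an arc $e$ inside a component of $L$, let $R'_e\in[R_e,2R_e]$ be computed deterministically from $\wt w$. Let $i(e)$ be the largest integer $i\ge0$ with $2^{-i}\ge KR'_e$, or $0$ if there is none. Since $R_e\ge1/(2n)$, we have $i(e)<\ell$. Moreover,
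\begin{equation}\label{eq:rate}
2^{-i(e)}\le4KR_e,\qquad\text{and}\qquad R_e\le2^{-i(e)}/K\ \text{ if }i(e)\ge1.
\end{equation}
The \emph{sample} is the vector $w$ with $w_e=2^{i(e)}$ if $e\in E_{i(e)}$, and $w_e=0$ otherwise. Section~\ref{sec:sketches} shows how to recover it. We also recover a second sample $w'$, using independent hash functions.

Let $A_{i,k}=\{e\in E_i: i(e)>i,\ k_i(e)=k\}$, and let $\xi_{i,k}$ equal $\xi_i$ on $A_{i,k}$ and zero elsewhere. For every arc, $2^{i+1}\mathbf 1[e\in E_{i+1}]-2^i\mathbf 1[e\in E_i]=2^i\xi_i(e)\mathbf 1[e\in E_i]$. Summing over $i<i(e)$ gives
\begin{equation}\label{eq:tele}
w-E=\sum_{i,k}2^i\,\xi_{i,k}.
\end{equation}
An arc $e\in E_i$ with $i(e)\le i$ belongs to the sample. We can therefore subtract all such arcs from~\eqref{eq:sketch} and obtain $\partial\xi_{i,k}$ exactly.

\begin{claim}[Sampling]\label{cl:sample}
With high probability, $w$ has $O(Kn)$ nonzero entries, $\|L(w)-L_G\|_L\le\eta$, and $L(A_{i,k})\preceq O(q2^{-i}/K)\,L$ for all $i,k$.
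\end{claim}
\begin{proof}
All indicator variables below are $q$-wise independent over the arcs, so Bernstein's inequality (Lemma~\ref{lem:bern}) applies. The expected size of the sample is at most $4K\sum_{e\in E}R_e\le4Kn$, which gives the first statement.

The matrices $M_e=L^{+/2}\bb_e\bb_e^\T L^{+/2}$ have norm $R_e$ and satisfy $\sum_{e\in E}M_e\preceq I$. By~\eqref{eq:rate}, the terms of $\sum_{e\in E}(w_e-1)M_e$ have norm at most $1/K$ and total variance at most $1/K$. So the sum has norm $O(\sqrt{q/K})\le\eta$.

Finally, let $\theta=2^{-i}/K$. An arc of $E$ with $i(e)>i$ has $R_e\le\theta$ and lies in $A_{i,k}$ with probability $\theta$. So $\sum_{e\in A_{i,k}}M_e$ has mean at most $\theta I$, terms of norm at most $\theta$, and variance at most $\theta^2$. Its norm is therefore $O(q\theta)$.
\end{proof}

\paragraph{Test vectors.} Let $\gamma$ range over the powers of two in $[n^{-2},8n]$. Put $\Gamma_\gamma=(L+\gamma I)^{-1}$ and $P_{\gamma,c}=\gamma\Gamma_\gamma\chi_c$ for $c\in V$. Let $t_{-1}=0$ and $t_j=2^j/n$ for $0\le j<\ell$. For an index $\alpha=(\gamma,c,j)$ with $0\le j<\ell$, define $t_\alpha=t_j$ and
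\begin{gather*}
\psi_\alpha=\gamma^{-1/2}\big(\min(P_{\gamma,c},t_j)-\min(P_{\gamma,c},t_{j-1})\big),\qquad
\lambda_\alpha=\begin{cases}\mathbf 1&j=0,\\ 2P_{\gamma,c}/t_j&j\ge1,\end{cases}\\
\psi^*_\alpha=\gamma^{1/2}\,\Sigma^{-1}\Gamma_\gamma\chi_c,\qquad\text{where }\Sigma=\sum_\gamma\gamma\,\Gamma_\gamma^2 .
\end{gather*}
Minima are taken entrywise. Note that $0\le\psi_\alpha\le n$, and that $\lambda_\alpha\ge1$ on the support of $\psi_\alpha$. For $e=(u,v)$ write $\lambda_\alpha(e)=\lambda_\alpha(u)+\lambda_\alpha(v)$. The number
\[
a_{\alpha\beta}=\frac{t_\alpha}n+\sum_e\wt w_e\,\lambda_\beta(e)\,(\nabla_e\psi_\alpha)^2
\]
is at least $n^{-2}$, and it bounds the reference energy of $\psi_\alpha$ on the arcs that touch the support of $\psi_\beta$. All these objects depend only on $\wt w$.

\paragraph{Recovery.} We identify the plane with $\mathbb C$ and write $dp$ for area measure. Let $Q$ be the closed positive quadrant, and let $Q_0$ be the set of its interior points of modulus at most $2n^2$. For $p\in Q_0$ and $z\in Q\setminus\{p\}$ define
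\[
\varphi_p(z)=\arg\big((z^2-p^2)(z^2-\bar p^2)\big)\in\R/2\pi\mathbb Z .
\]
This is the sum of the angles of $z$ seen from $p$ and from its three reflections in the axes. The reflections make $\varphi_p$ vanish on both axes, which is what localizes the error. The algorithms below are stated in exact arithmetic. Precision is treated in Section~\ref{sec:proof}.

\begin{algorithm}[H]
\caption{\textsc{Sparsify}}\label{alg:main}
\begin{algorithmic}[1]
\State Recover the reference weights $\wt w$ and the samples $w,w'$. Set $w^0\gets(w+w')/2$.
\State Compute every $\partial\xi_{i,k}$ from $\mm_{i,k}$ and $w$.
\State $\widehat C\gets C(w)-\sum_{i,k}2^i\,\Dec(\partial\xi_{i,k})$ \Comment{kept implicitly}
\State For $g$ supported on $\mathrm{supp}(w^0)$, let $\Delta(g)=\max\big\{\|C(g)-\widehat C\|_L,\ \max_{e:\,w^0_e>0}|g_e/w^0_e-1|\big\}$.
\State \Return such a vector $g$ with $\partial g=\partial E$ and $\Delta(g)\le3\eta$. \label{line:opt}
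\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{Decoding an imbalance vector $b\in\mathbb Z^V$}\label{alg:decode}
\begin{algorithmic}[1]
\Procedure{Area}{$b,x,y,a,a'$}
\State $z_v\gets x_v/\sqrt a+\mathrm i\,y_v/\sqrt{a'}$ for all $v\in V$
\State \Return $-\frac{\sqrt{aa'}}{\pi}\int_{Q_0}\sin\big(\sum_vb_v\,\varphi_p(z_v)\big)\,dp$
\EndProcedure
\Procedure{Decode}{$b$}
\State \Return $\sum_{\alpha,\beta}\Area(b,\psi_\alpha,\psi_\beta,a_{\alpha\beta},a_{\beta\alpha})\ \psi^*_\alpha(\psi^*_\beta)^\T$
\EndProcedure
\end{algorithmic}
\end{algorithm}

The sine is well defined because $b$ is integral. Clearly $\Dec(-b)=-\Dec(b)$. The following is our main technical lemma.

\begin{lemma}[Decoding]\label{lm:main}
Let $A$ be a fixed set of arcs with $L(A)\preceq\theta L$. Let $\xi$ consist of $q$-wise independent uniform signs on $A$ and zeros elsewhere. With high probability,
\[
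\|C(\xi)-\Dec(\partial\xi)\|_L=O(\theta\log^5n).
\]
\end{lemma}

Its proof uses three claims. For $z=X+\mathrm iY\in Q$, let $d(z)=\min(X,Y)$ be the distance to the axes, and put
\[
\delta(z,z')=\min\{|z-z'|,\ d(z)+d(z')\}.
\]
This is the distance in $Q$ when travel along the axes is free. The first claim lets us apply spectral inequalities to it.

\begin{claim}[Embedding]\label{cl:embed}
There is a map $T$ from $Q$ to a Hilbert space with $\|T(z)-T(z')\|=\Theta(\delta(z,z'))$.
\end{claim}
\begin{proof}
For $p$ in the interior of $Q$, let $T(z)(p)=\max\{0,\ d(p)/2-|z-p|\}/d(p)$, and regard $T(z)$ as an element of $L^2(dp)$. The function $d$ is $1$-Lipschitz. So $T(z)(p)\ne0$ implies $\frac23d(z)<d(p)<2d(z)$ and $|z-p|<d(z)$. It follows that $\|T(z)\|=O(d(z))$, and that the integral of $d(p)^{-2}$ over the support of $T(z)$ is $O(1)$. Together with $|T(z)(p)-T(z')(p)|\le|z-z'|/d(p)$, this gives the upper bound.

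For the lower bound we may assume that $z\ne z'$, that $d:=d(z)\ge d(z')$, and that $d>0$. Consider the points $p$ with $|p-z|\le d/8$ such that $p-z$ makes an angle of at most $\pi/4$ with $z-z'$. They form a region of area $\Omega(d^2)$. In this region
\[
d(p)\le\tfrac98d,\qquad \tfrac12d(p)-|z-p|\ge\tfrac5{16}d,\qquad |z'-p|\ge|z-p|+|z-z'|/\sqrt2 .
\]
So $T(z)(p)-T(z')(p)=\Omega(\min\{d,|z-z'|\}/d)=\Omega(\delta(z,z')/d)$ throughout the region.
\end{proof}

The second claim bounds the error for a single pair of vectors.

\begin{claim}[Area Estimate]\label{cl:area}
Let $A,\theta,\xi$ be as in Lemma~\ref{lm:main}, and fix $x,y\in[0,n]^V$. Let $F$ be the set of arcs that have an endpoint in the support of $x$ and an endpoint in the support of $y$. Suppose that $a,a'\ge n^{-2}$ satisfy $\sum_{e\in F}\wt w_e(\nabla_ex)^2\le a$ and $\sum_{e\in F}\wt w_e(\nabla_ey)^2\le a'$. With high probability,
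\[
\big|x^\T C(\xi)y-\Area(\partial\xi,x,y,a,a')\big|\le O(\log^2n)\sqrt{\big(\theta a+\En_{A\cap F}(x)\big)\big(\theta a'+\En_{A\cap F}(y)\big)} .
\]
\end{claim}
\begin{proof}
We may assume $A\neq\emptyset$, so that $\theta\ge1/(2n)$. Write $z_v=X_v+\mathrm iY_v$ with $X=x/\sqrt a$ and $Y=y/\sqrt{a'}$. Then $|z_v|\le2n^2$. For $e=(u,v)$ let $\delta_e=\delta(z_u,z_v)$. If $e\notin F$, then $z_u$ and $z_v$ lie on a common axis, so $\delta_e=0$ and $\nabla_eX\,\nabla_eY=0$. Hence $\sum_e\wt w_e\delta_e^2\le2$. The inequality $L(A)\preceq\theta L$ extends coordinatewise to functions with values in a Hilbert space. So Claim~\ref{cl:embed} gives
\begin{equation}\label{eq:delta}
\sum_{e\in A}\delta_e^2=O(\theta).
\end{equation}

\emph{Drawing the arcs.} We draw $e=(u,v)$ as a path $\mathcal P_e$ from $z_u$ to $z_v$. If $\delta_e=|z_u-z_v|$, it is the straight segment. Otherwise it goes straight from $z_u$ to a nearest point on the axes, follows the axes to a point nearest to $z_v$, and goes straight to $z_v$. In both cases $\mathcal P_e$ consists of pieces of the axes and at most two other segments, each of length at most $\delta_e$. Define
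\[
W_e=(X_uY_v-X_vY_u)-\int_{\mathcal P_e}(X\,dY-Y\,dX).
\]
We claim that
\begin{equation}\label{eq:W}
|W_e|\le3\delta_e|z_u-z_v|+|\nabla_eX||\nabla_eY|.
\end{equation}
For a straight segment $W_e=0$. For the other paths the axes contribute nothing to the integral, and there are three cases up to exchanging $u$ and $v$.
\begin{itemize}
\item Both endpoints go to the $X$-axis. Then $W_e=(Y_u+Y_v)\nabla_eX$ and $\delta_e=Y_u+Y_v$.
\item Both go to the $Y$-axis. Then $W_e=-(X_u+X_v)\nabla_eY$ and $\delta_e=X_u+X_v$.
\item The point $z_u$ goes to the $X$-axis and $z_v$ to the $Y$-axis. The integral is $-X_uY_u-X_vY_v$, so
$W_e=2X_vY_u+2Y_u\nabla_eX-2X_v\nabla_eY-\nabla_eX\nabla_eY$. Here $\delta_e=Y_u+X_v\le|z_u-z_v|$.
\end{itemize}
Each case satisfies~\eqref{eq:W}. In particular $W_e=0$ for $e\notin F$. By Cauchy--Schwarz and~\eqref{eq:delta},
\begin{equation}\label{eq:Wsum}
\sqrt{aa'}\sum_{e\in A}|W_e|\le O(1)\sqrt{\theta a'\,\En_{A\cap F}(x)+\theta a\,\En_{A\cap F}(y)}+\sqrt{\En_{A\cap F}(x)\,\En_{A\cap F}(y)} .
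\end{equation}

\emph{Area as an integral of angles.} For $p\in Q_0$ not on any of the paths, let
\[
\Theta_p(e)=\sum_{p'\in\{\pm p,\pm\bar p\}}\mathrm{Im}\int_{\mathcal P_e}\frac{dz}{z-p'},\qquad\Phi_p=\sum_{e\in A}\xi_e\Theta_p(e).
\]
Thus $\Theta_p(e)$ is the continuous change of $\varphi_p$ along $\mathcal P_e$, and it is congruent to $\varphi_p(z_v)-\varphi_p(z_u)$ modulo $2\pi$. Since $\xi$ is integral, $\Phi_p\equiv-\sum_v(\partial\xi)_v\varphi_p(z_v)$. Therefore
\[
\Area(\partial\xi,x,y,a,a')=\frac{\sqrt{aa'}}\pi\int_{Q_0}\sin\Phi_p\,dp .
\]
The mean of $1/(z-p')$ over the circle $|p'|=r$ is $1/z$ if $r<|z|$ and $0$ if $r>|z|$. So its integral over the disc $|p'|\le2n^2$ is $\pi\bar z$, for every $z$ in that disc. The four reflections of $Q_0$ tile the disc up to a null set. By Fubini's theorem,
\[
\int_{Q_0}\Theta_p(e)\,dp=\pi\,\mathrm{Im}\int_{\mathcal P_e}\bar z\,dz=\pi\int_{\mathcal P_e}(X\,dY-Y\,dX).
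\]
Using $|s-\sin s|\le s^2$, we conclude that
\begin{equation}\label{eq:err}
\big|x^\T C(\xi)y-\Area(\partial\xi,x,y,a,a')\big|\le\sqrt{aa'}\Big(\int_{Q_0}\Phi_p^2\,dp+\sum_{e\in A}|W_e|\Big).
\end{equation}

\emph{The angles are small.} On the axes $z^2$ is real, so $(z^2-p^2)(z^2-\bar p^2)=|z^2-p^2|^2>0$. Hence the pieces of $\mathcal P_e$ on the axes contribute nothing to $\Theta_p(e)$. A segment of length at most $\delta$ subtends an angle of at most $\pi$ at any point. It subtends an angle $O(\delta/r)$ at a point whose distance from one of its endpoints is $r\ge2\delta$. Integrating in polar coordinates gives
\[
\int_{Q_0}\Theta_p(e)^2\,dp=O\big(\delta_e^2\log(2+n^2/\delta_e)\big)=O\big((\delta_e^2+n^{-4})\log n\big).
\]
By~\eqref{eq:delta} and $\theta\ge1/(2n)$, the sum of these integrals over $A$ is $O(\theta\log n)$.

Khintchine's inequality for the $q$-th moment needs only $q$-wise independence, and it gives $(\Ex\,\Phi_p^q)^{2/q}\le q\sum_{e\in A}\Theta_p(e)^2$. By Minkowski's inequality, the random variable $\int_{Q_0}\Phi_p^2\,dp$ has $L^{q/2}$-norm $O(q\theta\log n)$. By Markov's inequality it is $O(\theta\log^2n)$ with probability at least $1-2^{-q}$. Substituting this and~\eqref{eq:Wsum} into~\eqref{eq:err} proves the claim.
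\end{proof}

The third claim collects the properties of the test vectors. Let $J=O(\log^2n)$ be the number of pairs $(\gamma,j)$.

\begin{claim}[Test Vectors]\label{cl:frame}
For $x\perp\ker L$, the coefficients $\hat x_\alpha=\langle\psi^*_\alpha,x\rangle$ satisfy $x=\sum_\alpha\hat x_\alpha\psi_\alpha$ and $\sum_\alpha\hat x_\alpha^2\le5\ell\,x^\T Lx$. Moreover, $\psi_\alpha^\T L\psi_\alpha\le t_\alpha$ for every $\alpha$, and $\sum_\beta t_\beta\lambda_\beta(e)\le4J$ for every arc $e$.
\end{claim}
\begin{proof}
By Fact~\ref{fact:max}, $\gamma\Gamma_\gamma$ is doubly stochastic. Since $t_{\ell-1}\ge1$, we have $\sum_j\psi_{(\gamma,c,j)}=\gamma^{1/2}\Gamma_\gamma\chi_c$. Hence
\[
\sum_\alpha\hat x_\alpha\psi_\alpha=\sum_\gamma\gamma\Gamma_\gamma^2\,\Sigma^{-1}x=x,\qquad\sum_\alpha\hat x_\alpha^2=\ell\,x^\T\Sigma^{-1}x .
\]
For each nonzero eigenvalue $\mu$ of $L$, some $\gamma$ lies in $[\mu,2\mu)$, and then $\gamma/(\mu+\gamma)^2\ge1/(5\mu)$. So $x^\T\Sigma^{-1}x\le5x^\T Lx$.

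Let $P=P_{\gamma,c}$ and $f=\gamma^{1/2}\psi_\alpha$. The vector $f$ is a nondecreasing $1$-Lipschitz function of $P$, with values in $[0,t_\alpha]$. So $(\nabla_ef)^2\le\nabla_ef\,\nabla_eP$ for all $e$, and
\[
f^\T Lf\le f^\T LP=\gamma f^\T(\chi_c-P)\le\gamma t_\alpha .
\]
Finally, for fixed $(\gamma,j)$ and any vertex $u$ we have $\sum_ct_j\lambda_{(\gamma,c,j)}(u)\le2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:main}]
Let $Z=C(\xi)-\Dec(\partial\xi)$, and put
\[
\bar a_{\alpha\beta}=\theta a_{\alpha\beta}+\sum_{e\in A}\lambda_\beta(e)(\nabla_e\psi_\alpha)^2 .
\]
Claim~\ref{cl:frame}, the bound $L(A)\preceq\theta L$, and $\sum_\beta t_\beta\le2nJ$ give
\begin{equation}\label{eq:row}
\sum_\beta t_\beta\,\bar a_{\alpha\beta}\le10J\theta\,t_\alpha .
\end{equation}
Apply Claim~\ref{cl:area} to all $(nJ)^2$ pairs $(\psi_\alpha,\psi_\beta)$, with $a=a_{\alpha\beta}$ and $a'=a_{\beta\alpha}$. Its hypotheses hold because $\lambda_\alpha(e),\lambda_\beta(e)\ge1$ for $e\in F$. For the same reason, with high probability the error for every pair is $O(\log^2n)\sqrt{\bar a_{\alpha\beta}\bar a_{\beta\alpha}}$. On this event, for all $x,y\perp\ker L$,
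\begin{align*}
|x^\T Zy|&\le O(\log^2n)\sum_{\alpha,\beta}|\hat x_\alpha||\hat y_\beta|\sqrt{\bar a_{\alpha\beta}\bar a_{\beta\alpha}}\\
&\le O(\log^2n)\Big(\sum_{\alpha,\beta}\hat x_\alpha^2\,\frac{t_\beta\bar a_{\alpha\beta}}{t_\alpha}\Big)^{1/2}\Big(\sum_{\alpha,\beta}\hat y_\beta^2\,\frac{t_\alpha\bar a_{\beta\alpha}}{t_\beta}\Big)^{1/2}&&\text{by Cauchy--Schwarz}\\
&\le O(\log^2n)\cdot10J\theta\cdot5\ell\sqrt{x^\T Lx\cdot y^\T Ly}&&\text{by~\eqref{eq:row} and Claim~\ref{cl:frame}.}
\end{align*}
Since $J\ell=O(\log^3n)$, the lemma follows.
\end{proof}

Next we show that the sampled arcs support a sparsifier. This is only an existence statement, and the algorithm never computes the objects in its proof.

\begin{lemma}[Rerouting]\label{lm:support}
Fix weights $H\ge0$ on $E$ with $\frac12L_G\preceq L(H)\preceq2L_G$. With high probability over the sample $w$, there is a vector $f$ such that
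\[
\partial(w+f)=\partial E,\qquad|f_e|\le\eta H_e\ \text{ for all }e,\qquad\|C(w+f)-C(E)\|_L\le\eta .
\]
\end{lemma}

We split the sampling error among clusters of small resistance diameter and route each part electrically. A cluster may owe its small diameter to arcs far outside it. So we first give each cluster its own share of $H$.

\begin{claim}[Local Networks]\label{cl:networks}
For any weights $H\ge0$ and any $\rho>0$ there are numbers $\mu_c\ge0$, weights $N_c\ge0$ and sets $S_c\subseteq V$, indexed by $c\in V$, such that:
\begin{description}
\item[(1)] $\sum_c\mu_cN_c\le O(\log^6n)\,H$ entrywise;
\item[(2)] if $u,v$ lie in one component and $R^H_{uv}\le\rho$, then $\sum_{c:\,u,v\in S_c}\mu_c\ge1$;
\item[(3)] $(x_u-x_v)^2\le\rho\,\En_{N_c}(x)$ for all $u,v\in S_c$ and all $x$;
\item[(4)] every set $F$ of arcs inside $S_c$ with $L(F)\preceq2L(H)$ satisfies $L(F)\preceq L(N_c)$.
\end{description}
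\end{claim}
\begin{proof}
Let $\tau=4\rho$. For $0\le j<\ell$ let $\gamma_j=2^{-j}/\tau$ and $\Gamma^{(j)}=(L(H)+\gamma_jI)^{-1}$. The \emph{scale} of a vertex $v$ is the least $j$ with $\gamma_j\|\Gamma^{(j)}\chi_v\|_2^2\ge\tau$. It exists, because the left side is at least $1/(\gamma_jn)$. We have $\Gamma^{(0)}(v,v)\le\tau$ and
\[
\Gamma^{(j+1)}-\Gamma^{(j)}=\gamma_{j+1}\Gamma^{(j+1)}\Gamma^{(j)}\preceq\gamma_j(\Gamma^{(j)})^2 .
\]
So a vertex $v$ of scale $j$ has $\Gamma^{(j)}(v,v)\le\ell\tau$.

Fix $j$ such that the set $\Lambda$ of vertices of scale $j$ is nonempty. Write $\gamma=\gamma_j$, $\Gamma=\Gamma^{(j)}$ and $M=\Gamma^{-1}$. Let $h_c$, for $c\in\Lambda$, be the functions of Fact~\ref{fact:max}, and let $\nu_c=\gamma\sum_ah_c(a)$. For $v\in\Lambda$, the function $\Gamma(v,\cdot)$ is harmonic outside $\Lambda$, so
\begin{equation}\label{eq:hit}
\Gamma(v,a)=\sum_{c\in\Lambda}\Gamma(v,c)\,h_c(a).
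\end{equation}
Summing over $a$ shows that the function $\sum_{c\in\Lambda}\nu_c\Gamma(c,\cdot)$ equals $1$ on $\Lambda$. It is harmonic elsewhere, so it is at most $1$ everywhere. For $c\in\Lambda$ define
\begin{gather*}
\mu_c=2\ell^2\tau\nu_c,\qquad g_c=\Gamma(c,\cdot)/\tau,\qquad N_c(u,v)=2^{12}\ell^2\,H_{(u,v)}\,g_c(u)g_c(v),\\
S_c=\{u:\ g_c(u)\ge1/4,\ \Gamma(u,u)\le2\ell\tau\}.
\end{gather*}

\emph{Property (1).} Since $g_c\le\ell$, we have $\sum_{c\in\Lambda}\mu_cg_c(u)g_c(v)\le2\ell^3\sum_{c\in\Lambda}\nu_c\Gamma(c,u)\le2\ell^3$. Now sum over the $\ell$ scales.

\emph{Property (2).} Let $j$ be the scale of $v$. By~\eqref{eq:hit} and Cauchy--Schwarz,
\[
\tau\le\gamma\sum_a\Gamma(v,a)^2\le\sum_{c\in\Lambda}\nu_c\Gamma(v,c)^2 .
\]
The terms with $\Gamma(v,c)<\tau/2$ contribute at most $\tau/2$, and every $\Gamma(v,c)$ is at most $\ell\tau$. So the vertices $c\in\Lambda$ with $\Gamma(v,c)\ge\tau/2$ have total weight $\sum\mu_c\ge1$. By Fact~\ref{fact:max}, $|\Gamma(a,u)-\Gamma(a,v)|\le\rho$ for all $a$. For these $c$ we thus have $\Gamma(c,u)\ge\tau/4$. Also $\Gamma(u,u)\le\Gamma(u,v)+\rho\le2\ell\tau$. Hence $u,v\in S_c$.

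\emph{Property (3).} Write $g=g_c$, and shift $x$ so that $x_c=0$. Let $gx$ denote the entrywise product. Expanding the squares gives
\[
\mathcal Q:=(gx)^\T M(gx)=\sum_{e=(u,v)}H_e\,g_ug_v(\nabla_ex)^2+\sum_ux_u^2\,g_u(Mg)_u .
\]
The last sum vanishes, since $Mg=\chi_c/\tau$. So $\En_{N_c}(x)=2^{12}\ell^2\mathcal Q$. For $u\in S_c$ we have $(g_ux_u)^2\le\Gamma(u,u)\mathcal Q$, and hence $x_u^2\le32\ell\tau\mathcal Q$. Thus $(x_u-x_v)^2\le512\ell\rho\mathcal Q\le\rho\,\En_{N_c}(x)$ for $u,v\in S_c$.

\emph{Property (4).} For $e=(u,v)$ we have $g_u\nabla_ex=\nabla_e(gx)-x_v\nabla_eg$. Also $\En_H(gx)\le\mathcal Q$ and $\En_H(g)\le g^\T Mg\le\ell/\tau$. Therefore
\[
\En_F(x)\le32\big(\En_F(gx)+32\ell\tau\mathcal Q\,\En_F(g)\big)\le(64+2048\ell^2)\mathcal Q\le\En_{N_c}(x).\qedhere
\]
\end{proof}

The next claim is a variant of the variance bound of~\cite{JSSTZ}, in which the routing network may extend beyond the cluster.

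\begin{claim}[Local Repair]\label{cl:repair}
Let $N\ge0$ and $S\subseteq V$ satisfy $(x_u-x_v)^2\le\rho\,\En_N(x)$ for all $u,v\in S$ and all $x$. Let $F$ be a set of arcs inside $S$ with $L(F)\preceq L(N)$. Let $\zeta$ be supported on $F$, with $q$-wise independent mean zero entries such that $|\zeta_e|\le\kappa$ and $\Ex\zeta_e^2\le\kappa$, where $\kappa\rho\le4/K$. With high probability there is a vector $f$ with $\partial f=\partial\zeta$ such that, for some $\eta_0=O(\sqrt{q/K})$ and all $e,x,y$,
\[
|f_e|\le\eta_0N_e,\qquad|x^\T C(\zeta-f)y|\le\eta_0\sqrt{\En_N(x)\En_N(y)} .
\]
\end{claim}
\begin{proof}
We may assume $F\ne\emptyset$. The set $S$ lies in one component of $N$, and we restrict to that component. Fix $o\in S$. For $e\in F$, let $U^e$ solve $L(N)U^e=\bb_e$ with $U^e_o=0$, and let $f^e_{e'}=N_{e'}\nabla_{e'}U^e$ be the corresponding electrical flow. Put $U=\sum_e\zeta_eU^e$ and $f=\sum_e\zeta_ef^e$. Then $\partial f=\partial\zeta$.

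For $u\in S$ we have $U^e_u=\bb_e^\T L(N)^+\bb_{uo}$. Hence $|U^e_u|\le\rho$ and $\sum_{e\in F}(U^e_u)^2\le R^N_{uo}\le\rho$. Lemma~\ref{lem:bern} gives $|U_u|=O(\sqrt{q/K})$ on $S$. Since $U$ is harmonic outside $S$, the same bound holds for $\|U\|_\infty$. This proves the bound on $|f_e|$.

By~\eqref{eq:circ} and antisymmetry, the form $B(x,y)=x^\T C(\zeta-f)y$ is unchanged when constants are added to $x$ or $y$. So assume $x_o=y_o=0$. Write $x=x'+x''$, where $x'$ is harmonic outside $S$ and $x''$ vanishes on $S$. The energies of $x'$ and $x''$ sum to that of $x$. Split $y$ in the same way. Then
\[
B(x,y)=B(x',y')+B(x,y'')-B(y',x''),
\]
so it suffices to treat the following two cases.

\emph{The vector $y$ vanishes on $S$.} Since $L(N)U$ is supported on $S$,
\[
0=(Uy^2)^\T L(N)U=\sum_eN_e\nabla_eU\,\big(\overline{(y^2)}_e\nabla_eU+2\bar U_e\bar y_e\nabla_ey\big).
\]
Let $D^2=\sum_eN_e\bar y_e^2(\nabla_eU)^2$. As $\bar y_e^2\le\overline{(y^2)}_e$, Cauchy--Schwarz gives $D^2\le2\|U\|_\infty D\sqrt{\En_N(y)}$. Now $\bar y_e=0$ on $F$, so~\eqref{eq:circ} gives
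\[
|B(x,y)|\le2D\sqrt{\En_N(x)}\le4\|U\|_\infty\sqrt{\En_N(x)\En_N(y)} .
\]

\emph{Both vectors are harmonic outside $S$.} Let $\mathcal H$ be the space of such vectors that vanish at $o$, with squared norm $\En_N$. A unit vector of $\mathcal H$ is bounded by $\sqrt\rho$ on $S$, and hence everywhere. So an orthonormal basis $(y^j)$ of $\mathcal H$ satisfies $\sum_j(y^j_u)^2\le\rho$ for every vertex $u$.

For $e\in F$, let $Z_e$ be the antisymmetric operator on $\mathcal H$ that represents the form $C(\{e\}-f^e)$. Then $B$ is represented by $\sum_e\zeta_eZ_e$. Given $x,y\in\mathcal H$, put $\omega_{e'}=2\bar y_{e'}\nabla_{e'}x$ and $\phi=L(N)^+\sum_{e'}N_{e'}\omega_{e'}\bb_{e'}$. By~\eqref{eq:circ},
\[
x^\T C(\{e\}-f^e)y=\omega_e-\nabla_e\phi .
\]
The vector $\nabla\phi$ is the $N$-weighted orthogonal projection of $\omega$ onto gradients, so $\En_N(\phi)\le\sum_{e'}N_{e'}\omega_{e'}^2$. For unit vectors $x,y$ we get $|\omega_e|\le2\rho$ and $|\nabla_e\phi|\le\sqrt{\rho\cdot4\rho}$. Thus $\|Z_e\|\le4\rho$. Moreover,
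\[
\sum_{e\in F}(\omega_e-\nabla_e\phi)^2\le2\sum_{e\in F}\omega_e^2+2\sum_{e'}N_{e'}\omega_{e'}^2 .
\]
Summing over $y=y^j$ gives $\sum_e\|Z_ex\|^2\le8\rho\,(\En_F(x)+\En_N(x))\le16\rho\,\En_N(x)$. By antisymmetry, both matrix variances of $\sum_e\zeta_eZ_e$ are at most $16\kappa\rho$. Lemma~\ref{lem:bern} now bounds its norm by $O(\sqrt{q/K})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:support}]
Arcs with $i(e)=0$ have no sampling error. Fix $i\ge1$, and let $\kappa=2^i$ and $\rho=4\cdot2^{-i}/K$. Since $L\preceq4L(H)$, every arc of $E$ with $i(e)=i$ has $R^H_e\le\rho$ by~\eqref{eq:rate}. Apply Claim~\ref{cl:networks}. Let $F_c$ be the set of these arcs that lie inside $S_c$. By property (2), each of these arcs has $\mu(e):=\sum_{c:\,e\in F_c}\mu_c\ge1$.

Define $\zeta^c_e=(1-w_e)/\mu(e)$ on $F_c$, and zero elsewhere. Then $\sum_c\mu_c\zeta^c$ is the restriction of $E-w$ to the arcs with $i(e)=i$. Since $L(F_c)\preceq L_G\preceq2L(H)$, properties (3) and (4) allow us to apply Claim~\ref{cl:repair} to $(N_c,S_c,F_c,\zeta^c)$. Let $f^c$ be the resulting vector.

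By property (1), $|\sum_c\mu_cf^c|\le O(\eta_0\log^6n)H$ entrywise. By Cauchy--Schwarz and property (1) again,
\[
\Big|x^\T C\Big(\sum_c\mu_c(\zeta^c-f^c)\Big)y\Big|\le\eta_0\sum_c\mu_c\sqrt{\En_{N_c}(x)\En_{N_c}(y)}\le O(\eta_0\log^6n)\sqrt{\En_H(x)\En_H(y)} .
\]
Let $f$ be the sum of the vectors $\sum_c\mu_cf^c$ over the fewer than $\ell$ values of $i$. Both bounds in the lemma then hold with $O(\log^{7.5}n/\sqrt K)\le\eta$.
\end{proof}

\begin{theorem}[Correctness of Algorithm~\ref{alg:main}]\label{thm:correct}
With high probability there is a vector $g^*$ supported on $\mathrm{supp}(w^0)$ with $\partial g^*=\partial E$ and $\Delta(g^*)\le2\eta$, and every vector $g$ allowed in line~\ref{line:opt} is a directed $\e$-sparsifier of $G$ with $O(Kn)$ arcs.
\end{theorem}
\begin{proof}
\emph{The estimate is accurate.} By~\eqref{eq:tele},
\[
\widehat C-C(E)=\sum_i2^i\sum_k\big(C(\xi_{i,k})-\Dec(\partial\xi_{i,k})\big).
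\]
Fix $i$. Let $s_{i,k}$ be the restriction of $s_i$ to $A_{i,k}$, and let $Z_k=C(s_{i,k})-\Dec(\partial s_{i,k})$. The decoder is odd, so the inner sum equals $\sum_k\sigma_i(k)Z_k$.

The sets $A_{i,k}$ are determined by $k_i$ and by the levels below $i$. They are therefore independent of $s_i$ and $\sigma_i$. By Claim~\ref{cl:sample} and Lemma~\ref{lm:main}, with high probability every $\|Z_k\|_L$ is at most $r=O(2^{-i}\log^6n/K)$. The matrices $Z_k$ do not depend on $\sigma_i$. Conditioning on them, Lemma~\ref{lem:bern} gives $\|\sum_k\sigma_i(k)Z_k\|_L=O(r\sqrt{Kq})$. Summing over $i$, we obtain
\begin{equation}\label{eq:hat}
\|\widehat C-C(E)\|_L=O(\log^{7.5}n/\sqrt K)\le\eta .
\end{equation}

\emph{A good vector exists.} By Claim~\ref{cl:sample} and~\eqref{eq:ref}, both $L(w)$ and $L(w')$ lie between $\frac12L_G$ and $2L_G$. The two samples are independent. Apply Lemma~\ref{lm:support} to $w$ with $H=w'$, and to $w'$ with $H=w$, obtaining $f$ and $f'$. The vector $g^*=w^0+(f+f')/2$ satisfies
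\[
\partial g^*=\partial E,\qquad|g^*-w^0|\le\eta w^0,\qquad\|C(g^*)-C(E)\|_L\le\eta .
\]
By~\eqref{eq:hat}, $\Delta(g^*)\le2\eta$.

\emph{Every output is a sparsifier.} Suppose that $\partial g=\partial E$ and $\Delta(g)\le3\eta$. Then $g$ is nonnegative and is supported on $O(Kn)$ arcs of $E$. By~\eqref{eq:hat}, $\|C(g-E)\|_L\le4\eta$. Also
\[
\|L(g-E)\|_L\le3\eta\,\|L(w^0)\|_L+\eta\le3\eta(1+\eta)+\eta\le5\eta .
\]
So~\eqref{eq:split} gives $\|\vec L(g-E)\|_L\le6\eta$. Since $\partial(g-E)=0$, the matrix $\vec L(g-E)$ annihilates $\ker L$ on both sides. Now $L\preceq2L_G$ yields~\eqref{eq:def} with $12\eta=\e$.
\end{proof}

\subsection{Maintenance of sketches}\label{sec:sketches}

Whether a present arc belongs to $E_i$ depends only on its hash values. So each $\mm_{i,k}$ is a linear function of $E$, and an update changes two entries of at most one vector per level. The hash functions are random polynomials of degree less than $q$ over a field of characteristic two and size $n^{O(1)}$. The signs $\sigma_i$ are stored explicitly.

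To recover the sample we use the method of~\cite{KLMMS}. For each $i$ we keep an independent CountSketch (Lemma~\ref{lem:cs}), with $O(K)$ buckets, of the matrix whose row $e'$ is $\bb_{e'}^\T$ if $e'\in E_i$ and zero otherwise.

Consider a candidate arc $e$ inside a component of $L$, and let $i=i(e)$. Multiplying the level $i$ sketch by $L^+\bb_e$ gives a CountSketch of the vector $\phi$ with entries
\[
\phi_{e'}=\mathbf 1[e'\in E_i]\cdot\bb_{e'}^\T L^+\bb_e .
\]
The entry $\phi_e$ is $R_e$ if $e$ is in the sample and $0$ otherwise. By Fact~\ref{fact:max}, every entry is at most $R_e$ in absolute value. By~\eqref{eq:ref} and~\eqref{eq:rate}, $\Ex\|\phi\|_2^2\le2^{-i}R_e\le4KR_e^2$. Lemma~\ref{lem:bern} then gives $\|\phi\|_2^2=O(KR_e^2)$ with high probability. So $O(K)$ buckets suffice to estimate $\phi_e$ within $R_e/4$. Testing the candidates one at a time recovers $w$ exactly, and an independent copy of these sketches recovers $w'$.

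Altogether we store $O(Kn\log^2n)$ counters of $O(\log n)$ bits, in addition to the hash functions and the reference sketch. An update takes $\log^{O(1)}n$ time.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:correct} gives correctness, and Section~\ref{sec:sketches} gives the sketch size and the update time. It remains to implement Algorithm~\ref{alg:main} in polynomial time and small space. We store $\wt w$, the two samples and the vectors $\partial\xi_{i,k}$, and we abort if a sample is too large. Everything else is recomputed when needed, to additive error $n^{-c}$ for a sufficiently large constant $c$.

\paragraph{Evaluating the decoder.} The nonzero eigenvalues of $L$, $L+\gamma I$ and $\Sigma$ lie between $n^{-O(1)}$ and $n^{O(1)}$. So $L^+$, $L^{+/2}$, $\Gamma_\gamma$ and $\Sigma^{-1}$ can be applied to a vector by power series with polynomially many terms, keeping $O(1)$ vectors in memory. This computes any $R'_e$, $\psi_\alpha$, $\psi_\alpha^*$ or $a_{\alpha\beta}$.

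In each call of $\Area$ we have $\|b\|_1\le2n^2$, and the integrand is bounded by $1$. The discs of radius $r$ around the points $z_v$ have total area at most $\pi nr^2$. Outside these discs, the derivatives of the integrand in $p$ and in the points $z_v$ are $O(n^2/r)$. Take $r=n^{-O(1)}$. A Riemann sum on a grid of mesh $n^{-O(1)}$, computed with $O(\log n)$-bit numbers, then attains the required accuracy. Summing over $i,k,\alpha,\beta$ one term at a time, we can apply $\widehat C$ or its transpose to a vector in polynomial time and $n\log^{O(1)}n$ additional space.

\paragraph{Finding the weights.} Fix a spanning forest of $\mathrm{supp}(w^0)$. It spans every component of $G$. Treat the weights outside the forest as free variables in the box $0\le g_e\le2w^0_e$, which contains the corresponding weights of $g^*$. The equation $\partial g=\partial E$ determines the forest weights from them by additions and subtractions.

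The function $\Delta$ is a maximum of affine functions of the free variables, and it is $n^{O(1)}$-Lipschitz. We can find one of these affine functions whose value is within $\eta/10$ of the maximum in polynomial time. For the term $\|C(g)-\widehat C\|_L$, this is done by running the power method from each coordinate vector in turn. The gradient of the affine function found is an $(\eta/10)$-subgradient of $\Delta$.

The box has diameter $n^{O(1)}$. So after $n^{O(1)}$ steps of the projected subgradient method (see, e.g.,~\cite{Nesterov}), the average iterate has value at most $\Delta(g^*)+\eta/2$. The method stores only the current iterate, a subgradient and a running sum. Finally we round the free variables to $O(\log n)$ bits and compute the forest weights exactly. The result satisfies $\partial g=\partial E$ exactly, and $\Delta(g)\le3\eta$.
\end{proof}

\begin{thebibliography}{99}\small
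\bibitem{APPSV} A.~Ahmadinejad, J.~Peebles, E.~Pyne, A.~Sidford, S.~Vadhan. Singular value approximation and sparsifying random walks on directed graphs. FOCS 2023.
\bibitem{AGM12a} K.~J.~Ahn, S.~Guha, A.~McGregor. Analyzing graph structure via linear measurements. SODA 2012.
\bibitem{AGM12b} K.~J.~Ahn, S.~Guha, A.~McGregor. Graph sketches: sparsification, spanners, and subgraphs. PODS 2012.
\bibitem{ACL} R.~Andersen, F.~Chung, K.~Lang. Local graph partitioning using PageRank vectors. FOCS 2006.
\bibitem{ACKQWZ} A.~Andoni, J.~Chen, R.~Krauthgamer, B.~Qin, D.~P.~Woodruff, Q.~Zhang. On sketching quadratic forms. ITCS 2016.
\bibitem{CCF} M.~Charikar, K.~Chen, M.~Farach-Colton. Finding frequent items in data streams. ICALP 2002.
\bibitem{CCY} Y.~Chen, Y.~Chen, M.~Yang. A tight superlinear lower bound on the sketching dimension of weighted spectral sparsification. arXiv:2611.32524, 2026.
\bibitem{CKL} Y.~Chen, S.~Khanna, H.~Li. On weighted graph sparsification by linear sketching. FOCS 2022.
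\bibitem{CGPSSW} T.~Chu, Y.~Gao, R.~Peng, S.~Sachdeva, S.~Sawlani, J.~Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. FOCS 2018.
\bibitem{CKK18} M.~B.~Cohen, J.~Kelner, R.~Kyng, J.~Peebles, R.~Peng, A.~B.~Rao, A.~Sidford. Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations. FOCS 2018.
\bibitem{CKP17} M.~B.~Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~B.~Rao, A.~Sidford, A.~Vladu. Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs. STOC 2017.
\bibitem{CKP16} M.~B.~Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~Sidford, A.~Vladu. Faster algorithms for computing the stationary distribution, simulating random walks, and more. FOCS 2016.
\bibitem{FKN} A.~Filtser, M.~Kapralov, N.~Nouri. Graph spanners by sketching in dynamic streams and the simultaneous communication model. SODA 2021.
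\bibitem{HVG} D.~K.~Hammond, P.~Vandergheynst, R.~Gribonval. Wavelets on graphs via spectral graph theory. Appl.\ Comput.\ Harmon.\ Anal.\ 30(2), 2011.
\bibitem{JSSTZ} A.~Jambulapati, S.~Sachdeva, A.~Sidford, K.~Tian, Y.~Zhao. Eulerian graph sparsification by effective resistance decomposition. SODA 2025.
\bibitem{KLMMS} M.~Kapralov, Y.~T.~Lee, C.~Musco, C.~Musco, A.~Sidford. Single pass spectral sparsification in dynamic streams. FOCS 2014.
\bibitem{KNST} M.~Kapralov, N.~Nouri, A.~Sidford, J.~Tardos. Dynamic streaming spectral sparsification in nearly linear time and space. arXiv, March 2019. See also the joint paper with A.~Mousavifar, C.~Musco and C.~Musco, Fast and space efficient spectral sparsification in dynamic streams, SODA 2020.
\bibitem{Kitaev} A.~Yu.~Kitaev. Quantum measurements and the Abelian stabilizer problem. arXiv:quant-ph/9511026, 1995.
\bibitem{LMP} M.~Li, G.~L.~Miller, R.~Peng. Iterative row sampling. FOCS 2013.
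\bibitem{LMW} H.~Lin, V.~Mirrokni, D.~P.~Woodruff. Near-optimal space and time cut sparsification in turnstile streams. arXiv:2611.03604, 2026.
\bibitem{LNSW} Y.~P.~Liu, H.-A.~Nguyen, V.~Shah, D.~P.~Woodruff. A nearly optimal min-cut algorithm for dynamic streams. arXiv:2610.34097, 2026.
\bibitem{Nesterov} Yu.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.
\bibitem{PSZZ} R.~Peng, S.~Sachdeva, P.~Zhang, Y.~Zhao. Nested effective resistance partitions and Eulerian sparsification. arXiv:2612.03239, 2026.
\bibitem{SS11} D.~A.~Spielman, N.~Srivastava. Graph sparsification by effective resistances. SIAM J.\ Comput.\ 40(6), 2011.
\bibitem{Tropp} J.~A.~Tropp. User-friendly tail bounds for sums of random matrices. Found.\ Comput.\ Math.\ 12(4), 2012.
\bibitem{Zhao} Y.~Zhao. Fully dynamic spectral and cut sparsifiers for directed graphs. ICALP 2026.
\end{thebibliography}

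\appendix
\section{Supplementary material}

We state the three external results used above, and then prove Corollary~\ref{cor:apps}.

\begin{theorem}[Undirected Sparsification~\cite{KNST}]\label{thm:knst}
For every constant $\e_0\in(0,1)$, an unweighted undirected graph given by a dynamic stream has a linear sketch of $n\log^{O(1)}n$ bits, with update time $\log^{O(1)}n$, in which each measurement involves the edges at one vertex. From it one can recover, in $n\log^{O(1)}n$ time and with high probability, a weighted subgraph with $n\log^{O(1)}n$ edges whose Laplacian lies between $1-\e_0$ and $1+\e_0$ times that of the graph.
\end{theorem}

\begin{lemma}[CountSketch~\cite{CCF}]\label{lem:cs}
For every number of buckets $k$ there is a random linear map from $\R^{n^2}$ to $\R^{O(k\log n)}$ with the following properties. It is described by $\log^{O(1)}n$ bits, and each column has $O(\log n)$ nonzero entries, all $\pm1$, computable in $\log^{O(1)}n$ time. For any fixed $\phi$, with high probability every entry of $\phi$ can be estimated from the image within $O(\|\phi\|_2/\sqrt k)$.
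\end{lemma}

\begin{lemma}[Bernstein's Inequality with Limited Independence]\label{lem:bern}
Let $Z_1,\dots,Z_m$ be $q$-wise independent mean zero random square matrices of dimension at most $n$. Suppose that $\|Z_j\|\le r$, and that $\|\sum_j\Ex Z_jZ_j^\T\|$ and $\|\sum_j\Ex Z_j^\T Z_j\|$ are at most $v$. Then $\|\sum_jZ_j\|=O(\sqrt{vq}+rq)$ with probability at least $1-2n^22^{-q}$.
\end{lemma}
\begin{proof}
Let $Z=\sum_jZ_j$. For fully independent terms, $\Pr(\|Z\|\ge t)\le2n\exp(-t^2/(2v+2rt/3))$ by~\cite{Tropp}. Integrating gives $\Ex\|Z\|^q\le2n\cdot O(\sqrt{vq}+rq)^q$. We have $\|Z\|^q\le\mathrm{tr}\,(Z^\T Z)^{q/2}\le n\|Z\|^q$, and the expectation of the trace depends only on the joint laws of $q$ terms at a time. Apply Markov's inequality to the trace.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
These reductions are standard; see~\cite{CKP17,APPSV}.

(1) Apply Theorem~\ref{thm:main} to the bipartite graph that has an arc $(u^+,v^-)$ for each $(u,v)\in E$. In this graph, preserving imbalances means preserving all out-degrees and in-degrees. Let $f$ be the output minus the input. Take any $X$ with $X_{u^+}=x_u$ for all $u$, and any $Y$ with $Y_{v^-}=y_v$ for all $v$. All out-degrees of $f$ vanish, so $Y^\T\vec L(f)X=-x^\T(A_H-A)y$. Choose the remaining entries of $X$ and $Y$ to minimize their energies. The minima are the two quadratic forms in the statement.

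(2) Let $H$ be a directed $\e$-sparsifier with $\e\le1/4$. It is connected and Eulerian. Put $x=\vec L_G^+b$, $x'=\vec L_H^+b$ and $z=x'-x$. Then $\vec L_Hz=(\vec L_G-\vec L_H)x$. By~\eqref{eq:split} and~\eqref{eq:def},
\[
(\tfrac12-\e)\|z\|_{L_G}^2\le z^\T\vec L_Hz\le\e\|z\|_{L_G}\|x\|_{L_G},
\]
so $\|z\|_{L_G}\le4\e\|x\|_{L_G}$. For $b=\bb_{uv}$, the commute time between $u$ and $v$ is $|E|\,b^\T x=\frac12|E|\,x^\T L_Gx$ (see~\cite{CKP16}). The quantity $\frac12|E|\,(x')^\T L_Hx'$ approximates it within a factor $1\pm O(\e)$, and $|E|$ is a single counter. Now rescale $\e$.

(3) Write the weights in binary. Sketch the unweighted graph of each bit separately, and add the sparsifiers with the corresponding powers of two. Imbalances add, and~\eqref{eq:def} is preserved under such sums by Cauchy--Schwarz.
\end{proof}

\end{document}
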